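\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ind}{index}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
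\newcommand{\cS}{\mathcal{S}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Ktop}{K^{\mathrm{top}}}
\newcommand{\KK}{K\!K}
\newcommand{\CI}{\langle\mathcal{CI}\rangle}

\begin{document}

\title[The Bost conjecture for locally compact groups]{The Bost conjecture for locally compact groups and Banach coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any second countable, locally compact group. We prove the Bost conjecture for $G$: the assembly map into the $K$-theory of $L^1(G,A)$ is bijective for every separable $G$-$C^*$-algebra $A$, and $L^1(G)$ may be replaced by any unconditional completion. We also prove a version in which the coefficient algebra is an arbitrary Banach algebra. This yields Bost's Oka principle for all such groups. The proof transfers $K$-theory classes to a de Rham complex on a space of paths, with norm bounds independent of the length of the paths.

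It follows that locally compact groups with rapid decay satisfy the Baum--Connes conjecture. As a geometric application, we show that the maximal localised index of an equivariant Dirac-type operator whose curvature term is positive at infinity lies in the image of the assembly map.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Background}

Let $G$ be a locally compact group acting properly and isometrically on a complete Riemannian manifold $M$, and let $D$ be an equivariant Dirac-type operator. If $M/G$ is compact, then the index of $D$ is a value of the \emph{assembly map} \cite{BCH}, and so it is a topological object. For unimodular $G$, Guo, Hochs and Mathai \cite{GHM} constructed an index
\begin{equation}\label{eq loc}
\ind_G^{\mathrm{loc}}(D)\in K_*(C^*_{\max}(G))
\end{equation}
assuming only that $D$ is invertible outside a cocompact set. It is natural to ask whether this index, too, comes from the assembly map. For discrete groups, the reduced algebra and positive scalar curvature at infinity, that question was raised by Xie and Yu \cite{XY}. It cannot be settled by a general theorem on group $C^*$-algebras. Property (T) prevents the maximal assembly map from being surjective. The reduced one fails to be bijective with coefficients \cite{HLS}, and recent preprints \cite{OAI3} give counterexamples without coefficients.

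Bost's conjecture is that these failures disappear if one uses $L^1(G)$ instead. Lafforgue \cite{Laf02} constructed assembly maps
\begin{equation}\label{eq ass}
\mu_{\cA}^A\colon \Ktop_*(G,A)\to K_*(\cA(G,A))
\end{equation}
for all \emph{unconditional completions} $\cA(G)$ of $C_c(G)$, of which $L^1(G)$ is one. He proved bijectivity for a class containing the a-T-menable groups and the closed subgroups of reductive groups over local fields. Hyperbolic groups are covered as well \cite{Laf02,MY}. The conjecture with coefficients passes to colimits of discrete groups \cite{BEL}, to open subgroups, and from vertex stabilisers to groups acting on trees \cite{Par2}. One of its consequences for discrete groups, the $\ell^1$-Bass conjecture, is the subject of the recent preprint \cite{OAI1}.

A related problem goes back to Bost's noncommutative Oka principle \cite{Bost}. It asks whether the $K$-theory of $L^1(G,B)$, for a Banach algebra $B$, is unchanged if one imposes exponential decay on the functions involved. Bost proved this for classes of groups that include $\Z^n$ and $\R^n$.

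\subsection*{Results}

Our first result, Theorem \ref{thm Bost}, is that \eqref{eq ass} is an isomorphism for every second countable, locally compact group $G$, every $\cA(G)$ and every separable $G$-$C^*$-algebra $A$. The group need not be discrete, a Lie group, unimodular or compactly generated, and no geometric action is assumed to exist.

The second result, Theorem \ref{thm Banach}, extends this to coefficients in any Banach algebra $B$ with an isometric action. It shows that
\[
K_*(\cA(G,B)) \text{ does not depend on the unconditional completion } \cA(G).
\]
For weighted $L^1$-algebras, this is the Oka principle.

There are two applications to $C^*$-algebras. Locally compact groups with rapid decay satisfy the Baum--Connes conjecture (Corollary \ref{cor RD}). And if the curvature term in the Weitzenb\"ock formula for $D$ is uniformly positive at infinity, then \eqref{eq loc} lies in the image of the assembly map (Theorem \ref{thm index}). For discrete groups, Wang, Xie and Yu \cite{WXY} obtained such a conclusion assuming both the Bost conjecture and a sufficiently large lower bound on scalar curvature. We do not treat groupoids, and we make no claim about $C^*_{\red}(G)$ for groups such as $\mathrm{SL}(3,\Z)$.

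\subsection*{Techniques used}

By work of Higson, Kasparov and Trout \cite{HK,HKT} and Meyer and Nest \cite{MN}, it is enough to move a Bott element from the origin of $L^2(G)$ to a distance from the origin, in a way that is compatible with a given invertible element $u$ of the convolution algebra. For amenable $G$, one can move it to an almost invariant unit vector. In general there is no such vector, and we use a family of vectors, parametrised by a contractible space $X$ of paths of length $2T$ in $G$.

The group acts on $X$ up to homotopy, by adding a step at the start of a path. This lets $u$ act on differential forms on $X$. The idea of a transfer along a homotopy action comes from work on the Farrell--Jones conjecture, see \cite{BL}. What we need in addition is a bound on the norm of the transfer that is independent of $T$ and of the support of $u$. We obtain this from a Euclidean structure for which adding a step expands only one direction.

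To a path we attach the square root of a Gibbs density, in the spirit of \cite{BCG}. Its derivative has Hilbert--Schmidt norm $O(T^{-1/2})$, whereas we need a small \emph{trace} norm. The gap is closed by a smoothing map, which uses the fact that, at any fixed resolution, there are only $e^{CT}$ of these vectors. For non-discrete groups it is essential that $C$ does not depend on the resolution; we deduce this from Maurey's empirical method \cite{Pisier}. The summation over scales in the construction of the smoothing map is modelled on the relation between entropy and mean square error in \cite{GSV}. The idea of playing an exponential count of paths against a gain in high dimensions is one we associate with the proofs of the Bass conjectures in \cite{OAI1,OAI2}. No results from those preprints are used.

\subsection*{Outline of this paper}

Section \ref{sec prelim} collects the known facts we use, and Section \ref{sec results} contains the statements of the results. The space of paths is built in Section \ref{sec paths}. In Section \ref{sec smooth} we construct the smoothing map, which is used in Section \ref{sec control} to map the space of paths into $L^2(G)$. The transfer is carried out in Section \ref{sec transfer}. We deduce the results on assembly maps in Section \ref{sec assembly}, and the one on the localised index in Section \ref{sec index}.

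\section{Unconditional completions and localisation}\label{sec prelim}

From now on, $G$ is a second countable, locally compact Hausdorff group with a left Haar measure, and $\cH:=L^2(G,\R)$ is its left regular representation. A \emph{$G$-Banach algebra} is a Banach algebra with a strongly continuous, isometric action by $G$. All $G$-$C^*$-algebras are separable. We write $\otimes$ for the minimal tensor product of $C^*$-algebras and $\otimes_\pi$ for the projective tensor product. Commutators are graded.

\subsection{Unconditional completions}

An \emph{unconditional completion} is a Banach algebra $\cA(G)$ containing the convolution algebra $C_c(G)$ as a dense subalgebra, such that $|f_1|\le|f_2|$ implies $\|f_1\|\le\|f_2\|$. For a Banach space $B$, the space $\cA(G,B)$ is the completion of $C_c(G,B)$, where the norm of $f$ is the norm of $g\mapsto\|f(g)\|$ in $\cA(G)$. It is a Banach algebra if $B$ is a $G$-Banach algebra. We will use Morita invariance of the $K$-theory of nondegenerate Banach algebras \cite{Par1}. In particular, the inclusion of a full corner induces an isomorphism.

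Fix $\cA(G)$ and a $G$-Banach algebra $B$. For a $G$-$C^*$-algebra $A$, set
\[
\cF_*(A):=K_*\bigl(\cA(G,A\otimes_\pi B)\bigr).
\]
This is a natural direct summand of the analogous functor for the unitisation $B^+$. So in proofs we may, and will, take $B$ to be unital.

\begin{lemma}\label{lem functor}
\begin{enumerate}
\item[(a)] The functor $\cF$ has six-term exact sequences for extensions with a bounded linear section. It defines a homological functor on $\KK^G$ that commutes with countable direct sums.
\item[(b)] Let $\beta\colon A_1\to A_2$ be an equivariant $*$-homomorphism of nuclear $G$-$C^*$-algebras with a left inverse in equivariant $E$-theory. Then $\cF_*(A\otimes A_1)\to\cF_*(A\otimes A_2)$ is injective for all $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
The operations $-\otimes_\pi B$ and $\cA(G,-)$ preserve linearly split exact sequences and pointwise continuous homotopies. They also preserve full corners defined by invariant multiplier projections. So $\cF$ is split exact, homotopy invariant and stable, and hence factors through $\KK^G$ \cite{Thomsen,Meyer}. It is homological because mapping cone extensions are linearly split. It commutes with direct sums by continuity of $K$-theory.

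For (b), we may suspend and stabilise. Then there is an equivariant asymptotic morphism $\alpha$ from $A_2$ to $A_1$ such that $\alpha\circ\beta$ is homotopic to the identity. It defines an extension
\[
0\to C_0([1,\infty),A_1)\to E_\alpha\to A_2\to0,
\]
which has a completely positive section because $A_2$ is nuclear. The ideal is contractible, so $\cF_*(A\otimes E_\alpha)\cong\cF_*(A\otimes A_2)$. Evaluation at $1$ now gives a map $\alpha_*$ from $\cF_*(A\otimes A_2)$ to $\cF_*(A\otimes A_1)$. This construction is natural for $*$-homomorphisms on both sides, and hence homotopy invariant. So $\alpha_*\beta_*$ is the identity.
\end{proof}

\subsection{The Dirac morphism}

A $G$-$C^*$-algebra is \emph{weakly contractible} if it is zero in $\KK^K$ for all compact subgroups $K<G$. Let $\CI$ be the localising subcategory of $\KK^G$ generated by the algebras induced from compact subgroups.

\begin{theorem}[{Meyer--Nest \cite[Sections 4, 5 and 7]{MN}}]\label{thm MN}
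There is an exact triangle $\sP\to\C\to\mathsf N$ in $\KK^G$ with $\sP\in\CI$ and $\mathsf N$ weakly contractible. Both of these classes are closed under tensor products with arbitrary algebras, and an object in both is zero. Proper $G$-$C^*$-algebras lie in $\CI$. The functor $\Ktop_*(G,-)$ is homological, commutes with countable direct sums and vanishes on weakly contractible algebras.
\end{theorem}

The map $\sP\to\C$ is the \emph{Dirac morphism}.

\begin{theorem}[{Lafforgue \cite[Section 1.7]{Laf02}, with \cite{CEM}}]\label{thm proper}
The map $\mu_{\cA}^A$ is natural in $A$, and it is an isomorphism if $A$ is proper.
\end{theorem}

\subsection{Bott periodicity for Hilbert space}

Embed $\cH$ as the first summand of $\cH\oplus\cH$. Let $\cC$ be the $C^*$-algebra of this Hilbert space in the sense of \cite{HK,HKT}. It is the direct limit of the graded tensor products $C_0(\R)\hat\otimes C_0(V,\mathrm{Cl}(V))$ over the finite-dimensional subspaces $V$. We forget its grading. It is a nuclear $G$-$C^*$-algebra. For $\xi\in\cH$, there is a $*$-homomorphism $\beta_\xi\colon C_0(\R)\to\cC$, given for $\xi\in V$ by
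\[
\beta_\xi(f)(x,v)=f\bigl(x\hat\otimes1+1\hat\otimes(v-\xi)\bigr).
\]
We have $g\circ\beta_\xi=\beta_{g\xi}$. If $f$ is even, then $\beta_\xi(f)$ is the central element $f(\sqrt{x^2+|v-\xi|^2})$. If $f\in C_c^\infty(\R)$, then Duhamel's formula shows that $\xi\mapsto\beta_\xi(f)$ is $C^1$, with derivative bounded by a multiple of $\int|s\hat f(s)|\,ds$.

\begin{theorem}[{Higson--Kasparov \cite[Section 6]{HK}, see also \cite{HKT}}]\label{thm HK}
The class of $\beta_0$ in $E_G(C_0(\R),\cC)$ has a left inverse.
\end{theorem}

This part of \cite{HK} does not use properness of the action on the Hilbert space: affine actions are treated there by deforming them to linear ones.

Let $\cJ\subset\cC$ be the ideal generated by the elements $\beta_\xi(f)$ with $|\xi|\ge1/2$ and $f\in C_c(-1/4,1/4)$ even.

\begin{lemma}\label{lem J}
The $G$-$C^*$-algebra $\cJ$ is proper.
\end{lemma}
\begin{proof}
The generators span an invariant set in the centre of $\cC$, and generate a commutative algebra that acts nondegenerately on $\cJ$. For two generators, $\beta_\xi(f)\beta_{g\xi'}(f')=0$ if $|\xi-g\xi'|>1/2$. Matrix coefficients of $\cH$ vanish at infinity, so this holds for $g$ outside a compact set. Hence $G$ acts properly on the spectrum of that commutative algebra.
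\end{proof}

\section{Results}\label{sec results}

\subsection{Assembly maps}

\begin{theorem}[The Bost conjecture]\label{thm Bost}
For every unconditional completion $\cA(G)$ and every separable $G$-$C^*$-algebra $A$, the map
\[
\mu_{\cA}^A\colon\Ktop_*(G,A)\to K_*(\cA(G,A))
\]
is an isomorphism.
\end{theorem}

For Banach coefficients, we state the conjecture in the form used in \cite{MN}, as invertibility of the map induced by the Dirac morphism.

\begin{theorem}\label{thm Banach}
Let $B$ be a $G$-Banach algebra.
\begin{enumerate}
\item[(a)] For every unconditional completion $\cA(G)$, the Dirac morphism induces an isomorphism
\[
K_*(\cA(G,\sP\otimes_\pi B))\to K_*(\cA(G,B)).
\]
\item[(b)] \emph{(Oka principle.)} If $\cA(G)$ and $\cA'(G)$ are unconditional completions with $\|\cdot\|_{\cA'}\le\|\cdot\|_{\cA}$, then $\cA(G,B)\to\cA'(G,B)$ induces an isomorphism on $K$-theory.
\end{enumerate}
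\end{theorem}

These theorems are proved in Section \ref{sec assembly}. Any two unconditional completions can be compared via the maximum of their norms. Part (b) applies in particular to $L^1(G,e^{\ell};B)\to L^1(G,B)$, for any continuous length function $\ell$.

\begin{corollary}\label{cor RD}
The Baum--Connes conjecture holds for $G$ if and only if $L^1(G)\to C^*_{\red}(G)$ induces an isomorphism on $K$-theory. It holds if $G$ has the rapid decay property.
\end{corollary}
\begin{proof}
The Baum--Connes map factors through $\mu^{\C}_{\cA}$ whenever $\cA(G)$ maps to $C^*_{\red}(G)$ \cite{Laf02}. A group with rapid decay is unimodular \cite{JS}, and its Sobolev space $H^s(G)$ is an unconditional completion for large $s$, after rescaling the norm. This algebra has the same $K$-theory as $C^*_{\red}(G)$, by the spectral radius argument of \cite[Proposition 1.2]{Laf00}, which applies verbatim to unimodular groups.
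\end{proof}

\subsection{The localised index}

Suppose that $G$ is unimodular, and acts properly and isometrically on a complete Riemannian manifold $M$. Let $D$ be an odd, symmetric, equivariant first order operator on a graded Hermitian $G$-vector bundle $E\to M$. Assume that
\[
D^2=\nabla^*\nabla+W,
\]
for an invariant Hermitian connection $\nabla$ and a bundle endomorphism $W$, and that $W\ge c^2>0$ outside a cocompact set. An example is a Spin-Dirac operator for a metric whose scalar curvature is uniformly positive outside such a set.

\begin{theorem}\label{thm index}
The index $\ind_G^{\mathrm{loc}}(D)$ lies in the image of the maximal assembly map $\Ktop_0(G)\to K_0(C^*_{\max}(G))$.
\end{theorem}

This theorem is proved in Section \ref{sec index}.

\begin{remark}
Suppose that the reduced assembly map for $G$ is injective, as it is for almost connected groups. Then Theorem \ref{thm index} implies that the maximal index of $D$ is determined by its image in $K_0(C^*_{\red}(G))$. Hence so is the invariant index, which is obtained in \cite{GHM} by applying the integration trace to the maximal index.
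\end{remark}

\section{Forms on a space of paths}\label{sec paths}

In this section, we construct the complex on which the transfer takes place. Fix a finite set $\Lambda$ of \emph{letters}, a set $\Theta\subset\Lambda^3$ of \emph{triples}, and a positive integer $L$. A triple $(\lambda_1,\lambda_2,\lambda_3)$ will stand for an approximate relation $\lambda_1\lambda_2\approx\lambda_3$.

\subsection{The space of paths}

A \emph{word} $w$ is a finite, possibly empty, sequence of letters and triples, called its \emph{events}. To each letter in $w$ we assign a time $t\ge0$, and to each triple two times $0\le t\le t'\le t+1$. We require the first time of each event to exceed the last time of the previous event by at least $1$. The possible times form a convex set $\Delta_w\subset\R^m$. There are three kinds of \emph{gluing maps}.
\begin{enumerate}
\item[(G1)] On the face $t'=t$ for a triple $(\lambda_1,\lambda_2,\lambda_3)$, replace this triple by the letter $\lambda_3$, and omit $t'$.
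\item[(G2)] On the face $t'=t+1$, replace the triple by the two letters $\lambda_1,\lambda_2$, and keep all times.
\item[(G3)] On the set where the last event starts at a time $\ge L$, omit this event and its times.
\end{enumerate}
Let $X$ be the space obtained by gluing the sets $\Delta_w$ along these maps. A \emph{$C^1$ function on $X$} is a family of $C^1$ functions on the sets $\Delta_w$, compatible with the gluing maps.

For a positive integer $n$, triangulate $\R^m$ by the hyperplanes $nt_i\in\Z$ and $n(t_i-t_j)\in\Z$. The vertices of each simplex are totally ordered by the coordinatewise order. The sets $\Delta_w$ and the domains of the gluing maps are subcomplexes, and the gluing maps are simplicial and order preserving. Let $\Omega$ be the complex of families of piecewise polynomial differential forms on the sets $\Delta_w$ that are compatible with pullback along the gluing maps. By (G3), such a family is determined by its restrictions to the finitely many simplices on which all events start at times $\le L$. Let $\ev\colon\Omega\to\C\subset\Omega$ be evaluation at the point $\Delta_\emptyset$.

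Write $\one=(1,\dots,1)$. We give $\R^m$ the Euclidean structure whose dual norm is
\begin{equation}\label{eq metric}
|\alpha|^2=\sum_i\alpha(e_i)^2+\alpha(\one)^2.
\end{equation}
Then $|\one|\le1$ and $|\one-e_1|\le\sqrt2$. The norm $\|\omega\|_\infty$ of a form is the supremum of its absolute values on orthonormal tuples of vectors, over all degrees, words and points. It is finite, since the maps (G3) are Riemannian submersions. We do not need the other gluing maps to be isometric.

\subsection{Homotopy operators}

For $\lambda\in\Lambda$, define
\[
\phi_\lambda\colon\Delta_w\to\Delta_{\lambda w},\qquad\phi_\lambda(t)=(0,t+\one).
\]
These maps are simplicial and commute with the gluing maps, so they act on $X$ and on $\Omega$.

\begin{lemma}\label{lem ops}
With respect to $\|\cdot\|_\infty$, the following hold.
\begin{enumerate}
\item[(a)] For all $\lambda\in\Lambda$, $\|\phi_\lambda^*\|\le\sqrt2$.
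\item[(b)] For $\theta=(\lambda_1,\lambda_2,\lambda_3)\in\Theta$, there is an operator $H_\theta$ with $\|H_\theta\|\le3$ and $[d,H_\theta]=\phi_{\lambda_3}^*-\phi_{\lambda_2}^*\phi_{\lambda_1}^*$.
\item[(c)] There is a bounded operator $H_\infty$ with $[d,H_\infty]=1-\ev$.
\item[(d)] If $n$ is large enough, there is an operator $k$ with $\|k\|\le1$ such that $1-[d,k]$ is bounded and has finite rank.
\end{enumerate}
The operators in (b)--(d) have degree $-1$.
\end{lemma}
\begin{proof}
The transpose of the linear part of $\phi_\lambda$ deletes the first component of a covector $\alpha$. This preserves \eqref{eq metric} if that component is zero, and in general multiplies it by at most $2$. So one singular value is at most $\sqrt2$, and all others are at most $1$. Hence volumes of all dimensions are multiplied by at most $\sqrt2$, which gives (a).

For (b), consider the maps $\Delta_w\to\Delta_{\theta w}$ given by
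\[
t\mapsto(0,a,t+(1+a)\one),\qquad a\in[0,1].
\]
They commute with the gluing maps. By (G1) and (G2), they form a homotopy from $\phi_{\lambda_3}$ to $\phi_{\lambda_1}\phi_{\lambda_2}$. Let $H_\theta$ be minus the usual homotopy operator. It preserves piecewise polynomial forms: for $t$ in a given simplex, the values of $a$ at which the track of $t$ changes simplex are affine functions of $t$, in a fixed order. The maps in the homotopy multiply volumes by at most $2$, and the velocity is $\one-e_1$. So $\|H_\theta\|\le2\sqrt2$. Part (c) follows in the same way from the homotopy $t\mapsto t+a\one$, $a\in[0,L]$, and (G3).

For (d), we use Dupont's operator \cite{Dupont} on each simplex. It commutes with all order preserving simplicial maps, so it acts on $\Omega$. With the right sign, $1-[d,k]$ is the projection onto Whitney forms, given by integration over simplices. This is bounded and has finite rank. On a standard simplex, $k$ is a finite sum of compositions of cone homotopy operators and products with Whitney forms, so it is bounded in the supremum norm. The relevant simplices have finitely many shapes, independent of $n$, scaled by $1/n$. As $k$ lowers degrees by one, $\|k\|=O(1/n)$.
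\end{proof}

From now on, $n$ is chosen as in (d).

\subsection{Coefficients}

Let $R$ be a unital Banach algebra. The norm $\|\cdot\|_\infty$ is defined on $\Omega\otimes R$ as before. By pairing with functionals on $R$, we see that operators on $\Omega$ extend with the same norms. For $\sigma\in(0,1]$, let $\Omega_R$ be the completion of $\Omega\otimes R$ in the norm $\max(\|\omega\|_\infty,\sigma\|d\omega\|_\infty)$. Then $d$ is bounded on $\Omega_R$. For a homogeneous operator $Y$,
\begin{equation}\label{eq graph}
\|Y\|_{\Omega_R}\le\|Y\|_\infty+\sigma\|[d,Y]\|_\infty.
\end{equation}
We fix $\sigma$ so small that $\|\phi_\lambda^*\|\le2$, $\|H_\theta\|\le4$ and $\|k\|\le2$ on $\Omega_R$. The norm of $d$ will never enter an estimate.

A $C^1$ function $P\colon X\to R$ acts on $\Omega_R$ by left multiplication, and $[d,P]=dP\wedge$. Indeed, its Bernstein polynomials on the simplices are compatible with simplicial maps and converge to it in $C^1$. We write $\|\cdot\|_1$ for the trace norm, and $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm.

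\begin{lemma}\label{lem wedge}
If $\Xi\colon X\to\cH$ and $p\colon\cH\to R$ are $C^1$, then
\[
\|[d,p\circ\Xi]\|\le\sup\|dp\|\cdot\sup\|d\Xi\|_1,
\]
both for $\|\cdot\|_\infty$ and on $\Omega_R$.
\end{lemma}
\begin{proof}
For a scalar covector $\alpha$, we have $\|\alpha\wedge\omega\|\le|\alpha|\|\omega\|$ pointwise. This is because an orthonormal tuple can be rotated so that $\alpha$ vanishes on all its members but one. Now use the singular value decomposition of $d\Xi$, and \eqref{eq graph}.
\end{proof}

\section{Smoothing near a measure}\label{sec smooth}

The next result is what turns Hilbert--Schmidt estimates into trace norm estimates. Balls $B(y,r)$ are closed.

\begin{proposition}\label{prop smooth}
Let $q\ge2$ and $0<r\le1/400$. Let $\mu$ be a $G$-invariant Borel measure on $\cH$ for which all balls of radius $1/2$ have measure at most $e^q$. Let $\cO$ be the interior of $\{y:\mu(B(y,r))\ge1\}$. Then there is an equivariant $C^1$ map $F\colon\cO\to\cH$ such that
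\[
|F(y)-y|\le\frac1{10},\qquad\|dF(y)\|_{\HS}^2\le\frac{60q}{\log(1/r)}+50.
\]
\end{proposition}

We construct a map $F_\tau$ for each scale $\tau\in[r^2,1/400]$, and then average over $\tau$. Fix $y\in\cO$, and a bounded Borel set $I\supset B(y,1/4)$ of finite measure. For a probability density $\pi$ with respect to $\mu$ that vanishes outside $I$, set $\bar\pi=\int\zeta\,\pi(\zeta)\,d\mu(\zeta)$ and
\[
c(\pi)=\frac12\int|\zeta-y|^2\pi\,d\mu+\frac12|\bar\pi-y|^2,\qquad
e(\pi)=\frac q{q+1}\int\pi^{1+1/q}\,d\mu.
\]
The functional $c+\tau e$ is strictly convex, continuous and coercive on the densities in $L^{1+1/q}(I)$. So it has a unique minimiser $\pi_\tau$. Let $V_\tau$ be the minimum value. The uniform density on $B(y,r)$ shows that $V_\tau\le r^2+\tau\le2\tau$.

\begin{lemma}\label{lem scale}
The density $\pi_\tau$ does not depend on $I$. The map $F_\tau(y):=\bar\pi_\tau$ is $C^1$, and
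\[
|F_\tau(y)-y|^2\le2\tau,\qquad\|dF_\tau(y)\|_{\HS}^2\le15q\,\frac{c(\pi_\tau)}\tau+50.
\]
\end{lemma}
\begin{proof}
Write $\pi=\pi_\tau$ and $w=2y-\bar\pi$. The minimiser is characterised by the existence of a number $\kappa$ such that, on $I$,
\begin{equation}\label{eq KKT}
\tau\pi(\zeta)^{1/q}=\bigl(\kappa-\tfrac12|\zeta-w|^2\bigr)_+.
\end{equation}
By Jensen's inequality, $|\bar\pi-y|^2\le c(\pi)\le2\tau$, and
\[
\int|\zeta-w|^2\pi\,d\mu=\int|\zeta-y|^2\pi\,d\mu+3|\bar\pi-y|^2\le4c(\pi).
\]
Integrating \eqref{eq KKT} against $\pi$, we find that $\kappa\le2V_\tau\le4\tau$. So $\pi$ vanishes outside $B(y,5\sqrt\tau)\subset B(y,1/4)$, and hence is independent of $I$.

For $y$ near a given point $y_0$, we may therefore use $I=B(y_0,1/2)$. For any $w\in\cH$, define $\pi$ by \eqref{eq KKT}, with $\kappa$ chosen so that $\int\pi\,d\mu=1$. By the implicit function theorem, $\kappa$ and $\bar\pi$ are $C^1$ in $w$. Differentiation shows that the derivative of $w\mapsto\bar\pi$ is the positive operator
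\[
\Sigma=\frac q\tau\int(\zeta-\zeta_*)\otimes(\zeta-\zeta_*)\,\pi^{1-1/q}\,d\mu,
\]
where $\zeta_*$ is the barycentre of $\pi^{1-1/q}\mu$. So the equation $w+\bar\pi=2y$ can be solved locally for $w$ as a $C^1$ function of $y$, and $dF_\tau=2\Sigma(1+\Sigma)^{-1}$. Since $4s^2/(1+s)^2\le s$ for $s\ge0$,
\[
\|dF_\tau\|_{\HS}^2\le\tr\Sigma\le\frac q\tau\int|\zeta-y|^2\pi^{1-1/q}\,d\mu.
\]
The set where $\pi\ge e^{-2q}$ contributes at most $2e^2q\,c(\pi)/\tau$ to the right hand side. Its complement contributes at most $25q\,e^{2-2q}e^q\le50$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop smooth}]
Consider the numbers $\tau_j=2^jr^2$, $j\ge0$, that are at most $1/400$. There are at least $\log(1/r)$ of these. Let $F$ be the mean of the maps $F_{\tau_j}$. It is equivariant by uniqueness of minimisers. For fixed $y$ and $I$, the number $V_\tau\ge0$ is defined for all $\tau>0$. Using $\pi_\tau$ as a competitor at scale $2\tau$, we get $V_{2\tau}\le2V_\tau-c(\pi_\tau)$. Hence
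\[
\sum_j\frac{c(\pi_{\tau_j})}{\tau_j}\le2\sum_j\Bigl(\frac{V_{\tau_j}}{\tau_j}-\frac{V_{2\tau_j}}{2\tau_j}\Bigr)\le\frac{2V_{\tau_0}}{\tau_0}\le4.
\]
The claim follows from Lemma \ref{lem scale} and convexity of $\|\cdot\|_{\HS}^2$.
\end{proof}

\section{The control map}\label{sec control}

Let $S$ be a compact, symmetric neighbourhood of the identity $e\in G$. The goal of this section is the following substitute for an almost invariant vector in $\cH$.

\begin{proposition}\label{prop control}
For every $\eta>0$, there are data $\Lambda$, $\Theta$ and $L$ as in Section \ref{sec paths}, a continuous partition of unity $(\chi_\lambda)_{\lambda\in\Lambda}$ on $S^2$, and a $C^1$ function $\Xi\colon X\to\cH$, such that
\begin{enumerate}
\item[(a)] $(\lambda_1,\lambda_2,\lambda_3)\in\Theta$ if $\chi_{\lambda_1}(h)\chi_{\lambda_2}(g)\chi_{\lambda_3}(gh)\ne0$ for some $g,h\in S$;
\item[(b)] $|\Xi|\ge1/2$ and $\|d\Xi\|_1\le\eta$ everywhere;
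\item[(c)] $|g\,\Xi(\phi_\lambda x)-\Xi(x)|\le\eta$ for all $x\in X$, if $\chi_\lambda(g)\ne0$.
\end{enumerate}
\end{proposition}

The proof involves a small number $r>0$ and a large integer $T$, and we take $L=2T$. In this section, $C$ denotes constants that are \emph{independent of $r$ and $T$}.

\subsection{Gibbs vectors}

Let $G_0$ be the open subgroup generated by $S$, and let $|\cdot|$ be the word length on it. The volume of $S^j$ grows at most exponentially. Fix $b>0$ such that $e^{-b|\gamma|/2}$ is integrable over $G_0$. Set $\ell(y)=\int|yz|\psi_0(z)\,dz$, for a continuous probability density $\psi_0$ supported in $S$. Then $\ell$ is within $1$ of the word length, and
\begin{equation}\label{eq unif}
\sup_{y\in G_0}|\ell(yo)-\ell(y)|\to0\quad\text{as }o\to e.
\end{equation}

A \emph{diffuse path} is a Borel family $m=(m_\tau)_{\tau\in[0,L)}$ of probability measures on a compact subset of $G_0$. Let $\psi(s)=\sqrt{2/T}\sin(\pi s/T)$ for $s\in[0,T]$, and $\psi(s)=0$ elsewhere. For $\gamma\in G_0$ and $s\in[0,T]$, set
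\[
\rho_m(\gamma,s)=\frac1T\int_s^{s+T}\!\!\int\ell(\gamma^{-1}y)\,dm_\tau(y)\,d\tau,\qquad
\nu_m(\gamma,s)=\frac{e^{-b\rho_m(\gamma,s)}}{\int_{G_0}e^{-b\rho_m(\gamma',s)}\,d\gamma'},
\]
\[
\xi_m(\gamma)=\Bigl(\int\psi(s)^2\nu_m(\gamma,s)\,ds\Bigr)^{1/2}.
\]
Then $\xi_m$ is a unit vector in $L^2(G_0,\R)\subset\cH$, and $\xi_{gm}=g\xi_m$ for $g\in G_0$. Under a bounded variation $\dot\rho$ of $\rho_m$, the function $\sqrt{\nu_m}$ varies by $-\frac b2\sqrt{\nu_m}\,(\dot\rho-\int\nu_m\dot\rho\,d\gamma)$. So the resulting variation of $\xi_m$ satisfies
\begin{equation}\label{eq Fisher}
|\dot\xi|^2\le\frac{b^2}4\iint\dot\rho^2\,\psi^2\nu_m\,d\gamma\,ds.
\end{equation}

\subsection{Counting Gibbs vectors}

For $i=4,5$, let $\cP_i$ be the set of diffuse paths $m$ for which there are $y_0\in S^i$ and $y_{j+1}\in y_jS^4$ such that $m_\tau$ is supported in $y_jS^9$ for all $\tau\in[j,j+1)$. Note that $S\cP_4\subset\cP_5$.

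\begin{lemma}\label{lem count}
For every $r>0$ and all large enough $T$, the set $\{\xi_m:m\in\cP_5\}$ is covered by at most $e^{CT}$ balls of radius $r/2$ with centres in that set.
\end{lemma}
\begin{proof}
Choose a finite set $\Lambda_0\subset G_0$ with $S^5\subset\Lambda_0S$. For $m\in\cP_5$, we can inductively find $z_0\in\Lambda_0$ and $z_{j+1}\in z_j\Lambda_0$ with $y_j\in z_jS$. There are at most $|\Lambda_0|^{2T}$ such sequences. Fix one, and consider the paths $m$ that give rise to it. Let $m^0$ be the path equal to the point mass at $z_j$ on $[j,j+1)$.

As $m_\tau$ is supported in $z_jS^{10}$, we have $|\rho_m-\rho_{m^0}|\le C$, and hence $\nu_m\le C\nu_{m^0}$. Apply \eqref{eq Fisher} along the segment between two such paths $m$ and $m'$. This gives
\begin{equation}\label{eq Lip}
|\xi_m-\xi_{m'}|\le C\|\rho_m-\rho_{m'}\|_{2},
\end{equation}
for the $L^2$-norm of the fixed probability measure $\psi^2\nu_{m^0}\,d\gamma\,ds$.

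For $0\le j<L$ and $y\in S^{10}$, consider the function
\[
f_{j,y}(\gamma,s)=2\cdot1_{[s,s+T]}(j)\,\bigl(\ell(\gamma^{-1}z_jy)-\ell(\gamma^{-1}z_j)\bigr).
\]
These functions are bounded by $C$, and $\rho_m-\rho_{m^0}$ is uniformly within $C/T$ of an average of them. Let $\delta>0$. By \eqref{eq unif}, at the cost of a further error $\delta$ we may restrict $y$ to a finite set $Y_\delta$ that is independent of $T$ and the $z_j$. Now sample $N$ independent terms from this average. Their mean has expected squared $L^2$-distance at most $C/N$ from the average. So the functions $\rho_m$ lie in $(L|Y_\delta|)^N$ balls of radius $C(T^{-1}+\delta+N^{-1/2})$ in $L^2$.

By \eqref{eq Lip}, we can choose $\delta$ and $N$, depending only on $r$, such that for large $T$ the corresponding sets of vectors $\xi_m$ have diameter at most $r/2$. The total number of these sets is at most $|\Lambda_0|^{2T}(2T|Y_\delta|)^N$. For large $T$, this is at most $(e|\Lambda_0|^2)^T$.
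\end{proof}

\begin{lemma}\label{lem measure}
For every $r>0$ and all large enough $T$, there is a $G$-invariant measure $\mu$ on $\cH$ such that all balls of radius $1/2$ have measure at most $e^{CT}$, while $\mu(B(\xi_m,r/2))\ge1$ for all $m\in\cP_4$.
\end{lemma}
\begin{proof}
Let $Z$ be the set of centres in Lemma \ref{lem count}. Let $\mu$ be the sum over $\zeta\in Z$ of the pushforwards of $dg/\vol(S)$ along the maps $g\mapsto g\zeta$. Let $m\in\cP_4$ and $g\in S$. Then $g^{-1}m\in\cP_5$, so $g\zeta\in B(\xi_m,r/2)$ for some $\zeta\in Z$. This gives the lower bound.

For $m\in\cP_5$, we have $|\rho_m(\gamma,s)-|\gamma||\le CT$, and so $0\le\xi_m(\gamma)\le e^{CT}e^{-b|\gamma|/2}$. Hence, for $\zeta,\zeta'\in Z$,
\[
\int_G\langle g\zeta,\zeta'\rangle\,dg=\int\zeta'(\gamma)\,d\gamma\int\zeta(g^{-1})\,dg\le e^{CT}.
\]
If a ball of radius $1/2$ contains $g_0\zeta'$ and $g\zeta$, then $\langle g_0^{-1}g\zeta,\zeta'\rangle\ge1/2$. Together with $|Z|\le e^{CT}$, this gives the upper bound.
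\end{proof}

\subsection{From words to diffuse paths}

Given $T$, choose a symmetric neighbourhood $O'$ of $e$ such that $(O')^L\subset S$, and such that the supremum in \eqref{eq unif} is at most $1/T$ for $o\in O'$. Choose a neighbourhood $O$ of $e$ with $y^{-1}Oy\subset O'$ for all $y\in S^{4L}$. For a finite set $\Lambda\subset S^2$, set
\[
\Theta=\{(\lambda_1,\lambda_2,\lambda_3)\in\Lambda^3:\lambda_1\lambda_2\in\lambda_3O\}.
\]
By compactness, we can choose $\Lambda$ and a partition of unity on $S^2$, with $\chi_\lambda$ supported so close to $\lambda^{-1}$, that part (a) of Proposition \ref{prop control} holds and $g\lambda\in O$ whenever $\chi_\lambda(g)\ne0$.

A point $t\in\Delta_w$ defines a random path in $G_0$, which equals $e$ before the first event. At the time of a letter, the path is multiplied on the right by that letter. For a triple with times $t_i\le t_{i+1}$, we make an independent random choice. With probability $t_{i+1}-t_i$, the path is multiplied by $\lambda_1$ at time $t_i$ and by $\lambda_2$ at time $t_{i+1}$. Otherwise, it is multiplied by $\lambda_3$ at time $t_i$. Let $m_\tau(t)$ be the law of its position at time $\tau$. For $\tau<L$, this is compatible with the gluing maps. So we obtain a function $\xi(t):=\xi_{m(t)}$ on $X$.

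\begin{lemma}\label{lem xi}
For all $x\in X$, we have $m(x)\in\cP_4$. The function $\xi$ is $C^1$, and $\|d\xi\|_{\HS}^2\le C/T$. If $\chi_\lambda(g)\ne0$, then $|g\,\xi(\phi_\lambda x)-\xi(x)|\le C/T$.
\end{lemma}
\begin{proof}
At most $L$ events start before time $L$, so all positions lie in $S^{4L}$. Changing the choice made at a completed triple therefore multiplies the position on the right by an element of $O'$. Changing it at a triple in progress multiplies the position by an element of $S^4$, and at most one triple is in progress at any time. Let $y(\tau)$ be the outcome in which every triple takes two steps. Then $m_\tau$ is supported in $y(\tau)S^5$. The path $y$ has at most two jumps, each in $S^2$, in any half-open unit interval. So $m(t)\in\cP_4$, with $y_j=y(j)$.

The function $\rho_{m(t)}(\gamma,s)$ is $C^1$ in $t$ away from the hyperplanes $t_i=s$ and $t_i=s+T$, and $|\partial_i\rho|\le C/T$. Indeed, moving a jump contributes at most $C/T$. So does changing a probability, because the two choices give integrands that differ by at most $C$ for one unit of time, and by at most $1/T$ afterwards. Since we integrate over $s$, dominated convergence shows that $\xi$ is $C^1$. By \eqref{eq Fisher}, $|\partial_i\xi|\le C/T$. At most $2L$ of these derivatives are nonzero at any point.

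Next, $\rho_{m(t+a\one)}(\gamma,s)=\rho_{m(t)}(\gamma,s-a)$, where for negative $s$ we use the same formula for $\rho$. So passing from $t$ to $t+a\one$ has the effect of translating $\psi$. By the triangle inequality in $L^2(\R)$,
\begin{equation}\label{eq flow}
|\xi(t+a\one)-\xi(t)|\le\|\psi(\cdot+a)-\psi\|_{L^2(\R)}\le\pi a/T.
\end{equation}
By \eqref{eq metric}, we conclude that $\|d\xi\|_{\HS}^2=\sum_i|\partial_i\xi|^2+|\partial_{\one}\xi|^2\le C/T$.

Finally, $gm(\phi_\lambda t)=o\,m(t+\one)$, where $o=g\lambda\in O$. Left translation by $o$ changes $\rho$ by at most $1/T$. So the last claim follows from \eqref{eq Fisher} and \eqref{eq flow}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop control}]
Fix $r\le1/400$, and let $T$ be large. Apply Proposition \ref{prop smooth} to the measure in Lemma \ref{lem measure}, with $q=CT$. The domain of the resulting map $F$ contains the open $r/2$-neighbourhood of $\xi(X)$, and $\|dF\|_{\HS}^2\le CT/\log(1/r)$. Set $\Xi=F\circ\xi$. Then $|\Xi|\ge9/10$, and by Lemma \ref{lem xi},
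\[
\|d\Xi\|_1\le\|dF\|_{\HS}\|d\xi\|_{\HS}\le\frac C{\sqrt{\log(1/r)}}.
\]
If $\chi_\lambda(g)\ne0$, then for large $T$ the segment from $\xi(x)$ to $g\,\xi(\phi_\lambda x)$ lies in the domain of $F$. By equivariance of $F$, the left hand side in (c) is at most $C/\sqrt T$. It remains to choose first $r$ small, and then $T$ large.
\end{proof}

\section{Transfer}\label{sec transfer}

Let $R$ be a unital $G$-Banach algebra. Let $\cR=R\oplus\cA(G,R)$ be the unital Banach algebra in which $R$ acts as measures supported at $e$. Let $p\colon\cH\to R$ be an equivariant $C^1$ map whose values are idempotents. Suppose that $p$ and $dp$ are bounded, and that $p(\xi)$ equals a constant $p_\infty$ for $|\xi|\ge1/2$. Let $R'\subset R$ be the commutant of the values of $p$. In this section, we prove the following result.

\begin{theorem}\label{thm transfer}
Suppose that $f\in C_c(G,R')$, and that $1+f$ is invertible in $\C\oplus\cA(G,R')$. Then
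\[
[1+p(0)f]=[1+p_\infty f]\quad\in K_1(\cR).
\]
\end{theorem}

Set $c_0=1+\sup\|p\|$ and $\delta=1/(4c_0^2)$. Choose $f'\in C_c(G,R')$ such that $f+f'+ff'$ and $f+f'+f'f$ have norms at most $\delta/4$. Let $S$ contain the supports of $f$ and $f'$. Apply Proposition \ref{prop control} for a number $\eta>0$, to be chosen below. In this section, $C$ denotes constants that depend only on $f$, $f'$ and $p$, and \emph{not on $\eta$ or $X$}.

\subsection{A path of Fredholm complexes}

Let $G$ act on $\Omega_R$ via its action on $R$ only. Consider the right Banach $\cR$-module
\[
\cM=\Omega_R\oplus\cA(G,\Omega_R),
\]
graded by the parity of forms. The operators from Section \ref{sec paths} act on it pointwise, and are $\cR$-linear. The constant functions form a copy of $\cR$ in $\cM$, and $\ev$ is a projection onto it.

For $g\in S^2$, set $\Phi_g=\sum_\lambda\chi_\lambda(g)\phi_\lambda^*$. For $g,h\in S$, set
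\[
H_{g,h}=\sum_{\theta=(\lambda_1,\lambda_2,\lambda_3)}\chi_{\lambda_1}(h)\chi_{\lambda_2}(g)\chi_{\lambda_3}(gh)H_\theta.
\]
Then $\|\Phi_g\|\le2$, $\|H_{g,h}\|\le4$ and $[d,H_{g,h}]=\Phi_{gh}-\Phi_g\Phi_h$.

For $a\in C_c(G,R)$ supported in $S^2$, let $\tilde a$ be left convolution by $g\mapsto a(g)\Phi_g$. Explicitly, for $\omega\in C_c(G,\Omega_R)$,
\[
(\tilde a\omega)(\gamma)=\int a(g)\,g\bigl(\Phi_g\,\omega(g^{-1}\gamma)\bigr)\,dg,
\]
and $(\tilde a\omega)(\gamma)=a(\gamma)\gamma(\Phi_\gamma\omega)$ for $\omega\in\Omega_R$. This operator commutes with $d$. Because the norm of $\cA(G)$ is unconditional, $\|\tilde a\|\le2\|a\|$. In the same way, left convolution by
\[
\gamma\mapsto\int f(g)\,g(f'(g^{-1}\gamma))\,H_{g,g^{-1}\gamma}\,dg
\]
is an operator $H_1$ with $\|H_1\|\le4\|f\|\|f'\|$ and $[d,H_1]=\widetilde{ff'}-\tilde f\tilde f'$. Define $H_2$ by interchanging $f$ and $f'$. With $U=1+\tilde f$ and $V=1+\tilde f'$, we obtain
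\begin{equation}\label{eq UV}
\|UV+[d,H_1]-1\|\le\delta/2,\qquad\|VU+[d,H_2]-1\|\le\delta/2.
\end{equation}
These estimates are where unconditionality is essential.

Consider $\cM^2=\cM\oplus\cM$, with the maximum norm and with the grading of the second summand reversed. Let $\cK$ be the closed span of the operators $\omega\mapsto\omega_0\lambda(\omega)$ on $\cM^2$, where $\omega_0\in\cM^2$ and $\lambda\colon\cM^2\to\cR$ is bounded and $\cR$-linear. It contains $\cR$ as a full corner, so $K_1(\cK)=K_1(\cR)$. Operators induced by bounded finite rank operators on $\Omega$ lie in $\cK$.

For $t\in[-1,2]$, let $U_t$ be $1$ for $t\le0$, $1+t\tilde f$ for $t\in[0,1]$, and $U$ for $t\ge1$. For $\kappa>0$, set
\[
\partial_t=\begin{pmatrix}d&\kappa U_t\\0&-d\end{pmatrix}.
\]
This is an odd operator on $\cM^2$, and $\partial_t^2=0$.

\begin{lemma}\label{lem param}
For a suitable $\kappa$, independent of $\eta$, there is a continuous path of odd operators $h_t$ with $\|h_t\|\le C$ and
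\[
[\partial_t,h_t]=1+Z_t+K_t.
\]
Here $Z_t$ and $K_t$ are continuous in $t$, $\|Z_t\|\le\delta$, $K_t\in\cK$ and $K_{-1}=K_2=0$. All of these operators preserve $\cR^2\subset\cM^2$, and commute with invariant values of $p$.
\end{lemma}
\begin{proof}
Set $h_t=\diag(k,-k)$ for $t\in[0,1]$, and
\[
h_{-1}=\begin{pmatrix}0&0\\\kappa^{-1}&0\end{pmatrix},\qquad
h_2=\begin{pmatrix}H_1&0\\\kappa^{-1}V&-H_2\end{pmatrix}.
\]
Then $[\partial_{-1},h_{-1}]=1$, and for $t\in[0,1]$,
\begin{align*}
[\partial_t,h_t]&=\begin{pmatrix}[d,k]&\kappa(kU_t-U_tk)\\0&[d,k]\end{pmatrix},\\
[\partial_2,h_2]&=\begin{pmatrix}UV+[d,H_1]&\kappa(H_1U-UH_2)\\0&VU+[d,H_2]\end{pmatrix}.
\end{align*}
Choose $\kappa$ so that the off-diagonal entries have norm at most $\delta/2$, and use \eqref{eq UV} and Lemma \ref{lem ops}(d). On $[-1,0]$ and $[1,2]$, where $\partial_t$ is constant, interpolate linearly.
\end{proof}

\subsection{Twisting by the control map}

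Let $P$ be an even idempotent operator on $\cM^2$. Call a continuous path $(F_t)_{t\in[-1,2]}$ of odd operators on $P\cM^2$ \emph{Fredholm} if it is invertible modulo $C_0((-1,2),\cK)$. The boundary map then assigns to its component from the odd to the even part an index in
\[
K_0(C_0((-1,2),\cK))=K_1(\cR).
\]
This index is additive, invariant under homotopies of the pair $(P,F)$, and zero for invertible paths.

For $s\in[0,1]$, let $P_s$ be multiplication by the function $p(s\,\Xi)$. This is a norm continuous path of idempotents, from the constant $p(0)$ to the constant $p_\infty$.

\begin{lemma}\label{lem Fred}
If $\varepsilon=\eta$ is small enough, then $F_{s,t}:=P_s(\partial_t+\varepsilon h_t)P_s$ is a Fredholm path for every $s\in[0,1]$.
\end{lemma}
\begin{proof}
Write $P=P_s$. By Lemma \ref{lem wedge}, $\|[d,P]\|\le C\eta$. By \eqref{eq graph}, $\|P\|\le c_0$ for small $\eta$. The values of $f$ commute with those of $p$. So $[\tilde f,P]$ is obtained from $\tilde f$ by multiplying the term $\chi_\lambda(g)\phi_\lambda^*$ by the function
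\[
p(s\,g\,\Xi\circ\phi_\lambda)-p(s\,\Xi).
\]
By Proposition \ref{prop control}, Lemma \ref{lem wedge} and \eqref{eq graph}, this function acts with norm at most $C\eta$. Hence $\|[\partial_t,P]\|\le C\eta$. For $Y=\partial_t+\varepsilon h_t$, it follows that $\|[Y,P]\|\le C\varepsilon$. The identity $(PYP)^2=PY^2P+P[Y,P]^2$ now gives
\[
F_{s,t}^2=\varepsilon P(1+Z_t+K_t)P+\varepsilon^2Ph_t^2P+P[Y,P]^2=\varepsilon\,(P+Z'+PK_tP),
\]
where $Z'=PZ'P$ and $\|Z'\|\le1/4+C\varepsilon$. As $C$ is independent of $\eta$, this is at most $1/2$ for small $\varepsilon$.
\end{proof}

\begin{lemma}\label{lem const}
Let $s\in\{0,1\}$ and $P=P_s$. The index of $F_{s,t}$ is $[1+Pf]$, up to a sign that depends only on conventions.
\end{lemma}
\begin{proof}
Now $P$ commutes with $\partial_t$ and $h_t$. So we may decrease $\varepsilon$, keeping $X$ fixed, without changing the index. The path is upper triangular for the decomposition $\cM^2=\cR^2\oplus(\ker\ev)^2$. The estimates in Lemma \ref{lem param} pass to the submodule $\cR^2$ and to the quotient by it. So both diagonal blocks are Fredholm, and the index is the sum of their indices.

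On the quotient, $[d,H_\infty]=1$. For $h'=\diag(H_\infty,-H_\infty)$, we therefore have $[\partial_t,h']=1+N_t$, where $N_t^2=0$ and $N_t$ commutes with $\partial_t$. Hence $h'_t=(1-N_t)h'$ satisfies $[\partial_t,h'_t]=1$. For small $\varepsilon$, linear interpolation between $h_t$ and $h'_t$ is a homotopy of Fredholm paths that ends at an invertible path. So this block has index zero.

On $P\cR^2$, the component from the odd to the even part is left multiplication by $\kappa P(1+tf)$ for $t\in[0,1]$, and it is constant for other $t$. Its index is the class of $1+Pf$, by the definition of the isomorphism $K_0(C_0((-1,2),\cR))\cong K_1(\cR)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm transfer}]
By Lemma \ref{lem Fred}, the index of $F_{s,t}$ is independent of $s$. Now apply Lemma \ref{lem const}.
\end{proof}

\section{The assembly map}\label{sec assembly}

In this section, we use Theorem \ref{thm transfer} to prove Theorems \ref{thm Bost} and \ref{thm Banach}. Let $\cF$ be as in Section \ref{sec prelim}.

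\begin{proposition}\label{prop vanish}
If $N$ is weakly contractible, then $\cF_*(N)=0$.
\end{proposition}
\begin{proof}
By suspending $N$, we see that it is enough to consider $\cF_1$. Set $Q=C_0(\R)\otimes(\cC/\cJ)$, and consider the maps
\begin{equation}\label{eq chain}
\cF_1(N)\to\cF_1(N\otimes C_0(\R^2))\xrightarrow{\beta_0}\cF_1(N\otimes C_0(\R)\otimes\cC)\to\cF_1(N\otimes Q).
\end{equation}
The first is the Bott isomorphism. The second is injective by Theorem \ref{thm HK} and Lemma \ref{lem functor}(b). The algebra $N\otimes C_0(\R)\otimes\cJ$ is weakly contractible, and proper by Lemma \ref{lem J}. So it is zero in $\KK^G$, by Theorem \ref{thm MN}. The extension defining $\cC/\cJ$ has a completely positive section, by nuclearity. Hence the third map is injective too. We show that the composition is zero.

Represent the Bott class as $[\mathsf b]-[\mathsf b_\infty]$, where $\mathsf b\in M_2(C_0(\R^2)^+)$ is a smooth projection, equal to the constant $\mathsf b_\infty$ outside a compact subset of $\R\times(-1/4,1/4)$. Let $p(\xi)$ be the image of $(1\otimes\beta_\xi)(\mathsf b)$ in $M_2(Q^+)$. Then $p$ is equivariant and $C^1$, with bounded derivative. By the definition of $\cJ$, we have $p(\xi)=\mathsf b_\infty$ if $|\xi|\ge1/2$.

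Every $x\in\cF_1(N)$ is the class of an invertible element $1+f$, where $f\in C_c(G,M_j(N\otimes_\pi B))$ for some $j$. Set
\[
R=M_j\bigl((N^+\otimes M_2(Q^+))\otimes_\pi B\bigr).
\]
In this algebra, the values of $p$ commute with the image of $M_j(N\otimes_\pi B)$. The map $\cF_1(N\otimes Q)\to K_1(\cR)$ is injective, since it is induced by matrix embeddings and inclusions of ideals in split extensions. It sends the image of $x$ under \eqref{eq chain} to $[1+p(0)f]-[1+\mathsf b_\infty f]$. This is zero by Theorem \ref{thm transfer}, so $x=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm Bost}]
Take $B=\C$. By Theorem \ref{thm MN} and Proposition \ref{prop vanish}, the morphism $\sP\otimes A\to A$ induces isomorphisms on both $\Ktop_*(G,-)$ and $\cF_*$. The algebras for which $\mu_{\cA}$ is bijective form a localising subcategory of $\KK^G$. By Theorem \ref{thm proper}, this contains $\CI$, and hence $\sP\otimes A$. So $\mu_{\cA}^A$ is bijective by naturality.
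\end{proof}

\begin{proof}[Proof of Theorem \ref{thm Banach}]
Part (a) follows from Proposition \ref{prop vanish} for $N=\mathsf N$. For (b), it is then enough to show that $\cA(G,A\otimes_\pi B)\to\cA'(G,A\otimes_\pi B)$ is an isomorphism on $K$-theory for $A\in\CI$. We may assume that $A$ is induced from a compact subgroup $K$. For such algebras, we follow \cite[Lemme 1.7.8]{Laf02}.

Let $\mathcal D$ be the algebra of $a\in C_c(G,A\otimes_\pi B)$ such that $\chi a=a$ for some $\chi\in C_c(G/K)$. It is dense in both completions. Let $a_1,a_2\in\mathcal D$. By properness of $G/K$, there is a compact set $Y\subset G$ such that, for all $a\in C_c(G,A\otimes_\pi B)$, the product $a_1aa_2$ has support in a fixed compact set, and has supremum norm at most a multiple of $\int_Y\|a(g)\|\,dg$. This integral is bounded by a multiple of any unconditional norm of $a$. Indeed, for suitable nonzero, nonnegative $\varphi,\varphi'\in C_c(G)$, we have $\varphi*\|a(\cdot)\|\ge\varphi'\int_Y\|a(g)\|\,dg$ pointwise. So $a_1aa_2\in\mathcal D$ for all $a$ in either completion. Thus $\mathcal D$ is a dense hereditary subalgebra of both, and the claim follows from \cite[Lemme 1.7.10]{Laf02}.
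\end{proof}

\section{The localised index}\label{sec index}

In this section, we prove Theorem \ref{thm index}. The maximal assembly map factors through $\mu^{\C}_{L^1}$. So by Theorem \ref{thm Bost}, it is enough to show that the index lies in the image of $K_0(L^1(G))$.

Let $\cE$ be the Hilbert $C^*_{\max}(G)$-module obtained by completing $\Gamma_c^\infty(E)$ for the inner product $\langle s,s'\rangle(g)=(s,gs')_{L^2}$. The localised maximal Roe algebra of \cite{GHM} is the algebra $\cK(\cE)$ of compact operators on $\cE$. In this picture, $\ind_G^{\mathrm{loc}}(D)$ is the Fredholm index of the regular self-adjoint operator $D$ on $\cE$. By finite propagation speed, $\Gamma_c^\infty(E)$ is a core for $D^2$. We write $\theta_{w,w'}$ for the operator $s\mapsto w\langle w',s\rangle$.

Let $\sE$ be the Banach space of measurable sections $s$ for which $x\mapsto\int_G|s(gx)|\,dg$ is square integrable over $M/G$. It is a right $L^1(G)$-module, and $\|\langle s,s'\rangle\|_{L^1}\le\|s\|_{\sE}\|s'\|_{\sE}$. In particular, $\sE\subset\cE$. By the Schur test and unimodularity, a $G$-invariant kernel $\kappa$ acts on both $\sE$ and $\cE$, with norm at most its \emph{Schur norm}
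\[
\max\Bigl(\sup_x\int|\kappa(x,y)|\,dy,\ \sup_y\int|\kappa(x,y)|\,dx\Bigr).
\]

Choose a smooth, real, invariant function $\varphi$ with cocompact support such that $W+\varphi^2\ge c^2$ everywhere. Let $\sG=(D^2+\varphi^2)^{-1}$.

\begin{lemma}\label{lem Kato}
The operator $\sG$ is given by a kernel of finite Schur norm. Furthermore, $\varphi\sG\varphi=Y_0+Y_1$, where $Y_0$ is a finite sum of operators $\theta_{s,s'}$ with $s,s'\in\Gamma_c^\infty(E)$, the Schur norm of $Y_1$ is less than $1$, and both terms are even and self-adjoint.
\end{lemma}
\begin{proof}
By Kato's inequality \cite{HSU,Gun}, the kernel of $(\nabla^*\nabla+W+\varphi^2)^{-1}$ on $L^2(E)$ is dominated by the kernel of the scalar operator $(\Delta+c^2)^{-1}$. So its Schur norm is at most $c^{-2}$. This kernel inverts $D^2+\varphi^2$ on the core $\Gamma_c^\infty(E)$, so it represents $\sG$ on $\cE$.

Cut off the kernel of $\varphi\sG\varphi$ near the diagonal and far from it. The errors tend to zero in the Schur norm, by cocompactness of the support of $\varphi$ and Dini's theorem. What remains is a continuous invariant kernel whose support is compact modulo $G$. Such a kernel is the integral over $G$ of the translates of a compactly supported one. Approximate the latter uniformly by finite sums of products $s(x)s'(y)^*$, with supports in a fixed compact set. Finally, take even, self-adjoint parts.
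\end{proof}

\begin{proof}[Proof of Theorem \ref{thm index}]
Set $\sG'=\sG+\sG\varphi(1-Y_1)^{-1}\varphi\sG$. This is an even, self-adjoint operator on $\cE$ that preserves $\sE$. Since $D^2\sG=1-\varphi^2\sG$,
\begin{equation}\label{eq param}
D^2\sG'=1-\varphi Y_0(1-Y_1)^{-1}\varphi\sG=1-\sum_i\theta_{s_i,w_i}.
\end{equation}
Here $s_i\in\Gamma_c^\infty(E)$, and $w_i=\sG\varphi(1-Y_1)^{-1}s_i'\in\sE$ for certain $s_i'\in\Gamma_c^\infty(E)$.

Let $\cS$ be the space of vectors $w$ in the domain of all powers of $D$ such that $D^jw\in\sE$ for all $j\ge0$. Suppose that $w\in\sE$ lies in the domain of $D^2$, and that $D^2w\in\cS$. The adjoint of \eqref{eq param} shows that
\[
Dw=\sG'D^3w+\sum_iw_i\langle Ds_i,w\rangle\in\sE,
\]
so $w\in\cS$. This applies to $w_i$, because $D^2w_i=\varphi s_i'-\varphi Y_0(1-Y_1)^{-1}s_i'\in\cS$. By \eqref{eq param}, it also shows that $\sG'\cS\subset\cS$.

Let $\mathcal I$ be the span of the operators $\theta_{w,w'}$ with $w,w'\in\cS$. It is an ideal in the algebra of operators on $\cS$ generated by $\mathcal I$, $D$ and $\sG'$. By \eqref{eq param} and its adjoint, $D$ is invertible modulo $\mathcal I$, with parametrix $\sG'D$. The associated index idempotent defines a class in $K_0(\mathcal I)$, whose image in $K_0(\cK(\cE))$ is the index of $D$. Now $\mathcal I$ consists of finite rank operators on the Banach $L^1(G)$-module $\sE$, for the $L^1(G)$-valued pairing $\langle-,-\rangle$. By naturality of Morita maps \cite{Laf02,Par1}, the map $K_0(\mathcal I)\to K_0(C^*_{\max}(G))$ therefore factors through $K_0(L^1(G))$.
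\end{proof}

\end{document}
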